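\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Ec}{\mathcal E}
\newcommand{\BB}{\mathbb B}
\newcommand{\HH}{\mathbb H^{n+1}}
\newcommand{\dist}{\operatorname{dist}}

\title{The Whitney extension problem for functions with bounded Laplacian and Lipschitz selections of Hessians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
{\renewcommand{\thefootnote}{}\footnotetext{{\it Math Subject Classification} 46E35, 35J47, 41A05, 46E15, 54C65}}

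\begin{abstract}
We solve the Whitney extension problem for the space of bounded functions $u$ on $\R^n$ with $Au\in L^\infty$, where $A$ is the Laplacian or any uniformly elliptic second order system with smooth coefficients. Data on an arbitrary set extend to this space provided their restrictions to subsets of boundedly many points do so uniformly, and the extension can be made linear. This finiteness property fails for an explicit elliptic operator of order four. As an application, the integrable harmonic functions on any open set form a complemented subspace of $L^1$.
\end{abstract}

\section{Introduction}

Let $n$ and $d$ be positive integers, and let
$$
A=\sum_{i,j=1}^n a_{ij}(x)\,\partial_i\partial_j
$$
be an operator acting on functions $u:\R^n\to\R^d$. The coefficients $a_{ij}=a_{ji}$ are real $d\times d$ matrices, smooth and bounded together with all their derivatives. We call $A$ {\it elliptic} if the matrix $A(x,\xi):=\sum a_{ij}(x)\xi_i\xi_j$ has an inverse of norm at most some constant $\Lambda$ for all $x$ and all unit vectors $\xi$. By $W^A$ we denote the space of bounded continuous functions $u$ for which the distribution $Au$ is bounded, with the norm
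$$
\|u\|_{W^A}:=\|u\|_\infty+\|Au\|_\infty .
$$

The main example is the Laplacian $\Delta$. The space $W^\Delta$ contains $C^{1,1}(\R^n)$. It is contained in the Zygmund space $Z(\R^n)$ of bounded continuous functions whose third differences of step $h$ are $O(|h|^2)$. For $n\ge2$ both inclusions are strict, as one sees by cutting off $x_1x_2\log(x_1^2+x_2^2)$ and $|x|^2\log|x|$.

Given a normed space $X$ of functions on $\R^n$ and a set $E\subset\R^n$, we equip the space $X|_E$ of restrictions with the norm $\|f\|_{X|_E}:=\inf\{\|u\|_X: u=f\text{ on }E\}$.

\begin{problem}\label{P1}
Let $E\subset\R^n$ be arbitrary. Which functions $f:E\to\R^d$ belong to $W^A|_E$? How large is $\|f\|_{W^A|_E}$, and can an extension of comparable norm be chosen to depend linearly on $f$?
\end{problem}

This is the extension problem of Whitney \cite{W1,W2} for the $L^\infty$-domain of an elliptic operator. For finite $E$ it is also a multivariate form of the extremal interpolation problem of Favard \cite{Fa}, which asks how small a derivative of an interpolant can be made. On the line the answer is given, up to constants, by divided differences; see \cite{Fa,dB}. In several variables, interpolation with the least uniform norm of the Laplacian was studied by Novikov and Shevaldin \cite{NS} and by Novikov \cite{N}; see also the survey \cite{SNS}. The results known to us concern lattices, or finite sets subject to geometric restrictions.

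For the classical smoothness spaces, the answer to Whitney's problem takes the following form. A space $X$ has {\it the finiteness property} if there are constants $N$ and $\gamma$ such that
$$
\|f\|_{X|_E}\le\gamma\sup\{\|f\|_{X|_S}: S\subset E,\ \#S\le N\}
$$
for every $E$ and every $f$ on $E$. Shvartsman \cite{S1} proved this for the Zygmund class defined by second differences, Brudnyi and Shvartsman \cite{BS2} for $C^{1,\omega}(\R^n)$, and Fefferman \cite{F1} for $C^{m-1,1}(\R^n)$ with any $m$. Linear extension operators for these spaces were constructed in \cite{BS1,F2}.

For $1<p<\infty$ the $L^p$-domain of $\Delta$ is the Sobolev space $W^{2,p}$. In that setting linear extension operators are due to Israel \cite{I} and to Fefferman, Israel and Luli \cite{FIL} for $p>n$, and to Yang, Yuan and Zhao \cite{YYZ} for $n=2$ and $p<2$. These results do not cover $p=\infty$. There the bound on $\Delta u$ controls one combination of second derivatives, while the others may drift logarithmically from scale to scale. To our knowledge, Problem \ref{P1} and the next question have been open for the Laplacian in every dimension $n\ge2$.

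\begin{problem}\label{P2}
Does $W^A$ have the finiteness property?
\end{problem}

We answer both problems for all elliptic operators of order two, and we show that the answer to Problem \ref{P2} can be negative for order four.

\section{Extension theorems and Lipschitz selections}

Our main result is the following.

\begin{theorem}\label{MAIN}
Let $A$ be an elliptic operator of order two as above. There are constants $N=N(n,d)$ and $\gamma=\gamma(A)$ such that for every set $E\subset\R^n$ the following holds.

(a) Let $f:E\to\R^d$. Suppose that for each $S\subset E$ with $\#S\le N$ there is a function $u_S$ such that $u_S=f$ on $S$ and $\|u_S\|_{W^A}\le1$. Then $f$ has an extension $u$ with $\|u\|_{W^A}\le\gamma$.

(b) There is a linear extension operator $T:W^A|_E\to W^A$ of norm at most $\gamma$.
\end{theorem}

For $A=\Delta$ the proof gives $N\le 2^{Cn^3}$. We do not determine the least $N$.

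A consequence is the solution, up to a constant factor, of the extremal interpolation problem on arbitrary finite sets. Put
$$
I_A(f,E):=\inf\{\|Au\|_\infty:\ u\in W^A,\ u=f\text{ on }E\}.
$$

\begin{corollary}\label{FAV}
If $A$ has constant coefficients and $E$ is finite, then
$$
\max_{S\subset E,\ \#S\le N}I_A(f,S)\ \le\ I_A(f,E)\ \le\ \gamma\max_{S\subset E,\ \#S\le N}I_A(f,S).
$$
\end{corollary}

Part (b) has an application to the Bergman space $b^1(\Omega)$ of integrable harmonic functions on an open set $\Omega$. Choe, Koo and Yi \cite{CKY} constructed bounded projections of $L^1(\Omega)$ onto $b^1(\Omega)$ for smooth bounded domains. On Lipschitz domains the orthogonal projection can be unbounded in $L^p$ even for some $1<p<\infty$; see \cite{CC}. We need no assumption on the boundary.

\begin{theorem}\label{BERG}
For every open set $\Omega\subset\R^n$, $n\ge2$, there is a linear projection of $L^1(\Omega)$ onto $b^1(\Omega)$ whose norm is bounded by a constant depending only on $n$. If $b^1(\Omega)$ is infinite dimensional, it is isomorphic to $\ell^1$.
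\end{theorem}

The space $W^A$ makes sense for operators of any order, but ellipticity alone does not imply the finiteness property.

\begin{theorem}\label{FOUR}
Let $A=\partial_1^4+\partial_2^4+\partial_3^4+\partial_1\partial_2\partial_3^2$ and $E=\{x\in\R^3:x_1x_2=0\}$. The operator $A$ is elliptic, and there is a function $f:E\to\R$ such that $f\notin W^A|_E$, although
$$
\|f\|_{W^A|_S}\le C(\#S)^2\quad\text{for every finite } S\subset E .
$$
\end{theorem}

Let us describe the proof of Theorem \ref{MAIN}. A function in $W^A$ is approximated on each ball by a quadratic polynomial. If balls are viewed as points of the hyperbolic space $\HH$, the Hessians of these polynomials form a mapping that is Lipschitz at distances at least $1$. This description of Zygmund functions is due to Shvartsman \cite{S2}; see also \cite{BS1}.

For finite $E$ we divide the balls into two classes. On a {\it flat} ball, $E$ lies on the graph of a Zygmund function. Since $A$ is elliptic and has order two, the second normal derivative can always be chosen so as to keep $Au$ bounded. The problem on such a ball therefore reduces to one for $Z(\R^{n-1})$, and we use induction on $n$. On the other balls, the data determine the approximating polynomial, up to an admissible error, once its Hessian is known. The Hessians are then found by a Lipschitz selection on $\HH$.

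The convex sets of admissible polynomials, the use of Helly's theorem, and the Calder\'on--Zygmund decomposition come from Fefferman \cite{F1}. Reduction of the dimension on cubes where $E$ lies on a graph was used by Israel \cite{I}. The selection step rests on a theorem of Fefferman and Shvartsman \cite{FS}. The induction passes through the space $Z(\R^n)$, so it also proves the finiteness property of that space, which is one case of a question in \cite{S2}.

\section{Quadratic approximations and traces to graphs}

The letters $C,c$ denote positive constants that depend only on $n,d,\Lambda$ and on bounds for finitely many derivatives of the $a_{ij}$. Balls are closed and Euclidean. We let $\Pc$ be the space of $\R^d$-valued polynomials of degree at most two. For a ball $B=B(x,r)$ and a continuous function $u$ we put
$$
\|u\|_B:=r^{-2}\sup_B|u|,\qquad [u]:=\sup_B\min_{P\in\Pc}\|u-P\|_B,\qquad \|u\|_Z:=\|u\|_\infty+[u].
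$$
The last expression is an equivalent norm on $Z=Z(\R^n)$, and we take it as the definition. On $\R^0$ all functions are constants.

Fix $\eta\in C_c^\infty(B(0,1))$ such that $\eta*P=P$ for $P\in\Pc$, and put $u_t:=u*\eta_t$, where $\eta_t=t^{-n}\eta(\cdot/t)$. Suppose that $[u]\le1$. Subtracting from $u$ its best approximation on a ball of radius $t$, we get
\begin{equation}\label{m1}
|\nabla^i(u_t-u_s)|\le C_it^{2-i}\quad (i\ge0,\ t/2\le s\le t),\qquad |\nabla^iu_t|\le C_it^{2-i}\quad(i\ge3).
\end{equation}
Summation over dyadic scales shows that $u\in C^1$ and
\begin{equation}\label{m2}
|u-u_t|\le Ct^2,\qquad|\nabla(u-u_t)|\le Ct .
\end{equation}
If also $|u|\le1$ on $B(x,1)$, then at the point $x$, for $0<t\le1$,
\begin{equation}\label{m3}
|u_t|+|\nabla u_t|\le C,\qquad|\nabla^2u_t|\le C\log(2/t).
\end{equation}
Conversely, by Taylor's formula, $\|u\|_Z\le C$ whenever $|u|\le1$ and for each $t\in(0,1]$ there is $v\in C^3$ with
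\begin{equation}\label{crit}
|u-v|\le t^2,\qquad|\nabla^3v|\le1/t .
\end{equation}

For elliptic $A$ we have the classical estimate
\begin{equation}\label{ell}
\|u\|_Z\le C(\|u\|_\infty+\|Au\|_\infty).
\end{equation}
Indeed, $Z=B^2_{\infty,\infty}$, $L^\infty\subset B^0_{\infty,\infty}$, and a parametrix of $A$ maps $B^0_{\infty,\infty}$ to $B^2_{\infty,\infty}$; see \cite[Ch.~13, \S8]{T}.

In Sections 3--5 the operator $A$ is {\it either elliptic or zero}, and $X$ is the space with the norm
$$
\|u\|_X:=\|u\|_Z+\|Au\|_\infty .
$$
Thus $X=W^A$ in the first case and $X=Z$ in the second. The unit ball of $X$ is equicontinuous and closed under locally uniform limits, so it is compact for locally uniform convergence. In particular, the infima in the trace norms are attained.

To {\it normalize} a ball $B=B(x,r)$ with $r\le1$ means to replace every function $u$ by $y\mapsto r^{-2}u(x+rOy)$, where $O$ is an orthogonal matrix. This turns $B$ into the unit ball and $A$ into an operator with the same kind of bounds. It preserves $[u]$, $\|u\|_B$ and $\|Au\|_\infty$.

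Finally, we identify $B(x,r)$ with the point $(x,r)$ of the upper half-space model of $\HH$, and denote the hyperbolic distance by $\varrho$. Part (ii) of the next lemma is a case of the estimates in \cite{S2}.

\begin{lemma}\label{LOC}
Let $B=B(x,r)$, $P\in\Pc$, $[u]\le1$ and $\|u-P\|_B\le1$.

(i) If $\varrho(B,B')\le R$, then $\|u-P\|_{B'}\le C(R)$.

(ii) If $P'\in\Pc$ and $\|u-P'\|_{B'}\le1$, then $|\nabla^2P-\nabla^2P'|\le C(1+\varrho(B,B'))$.

(iii) If $r\le1$ and $\|u\|_X\le1$, then $|P|+|AP|\le C$ on $B$.

(iv) Let $r\le1$, let $\theta$ be a smooth function supported in $B(x,2r)$ with $|\nabla^i\theta|\le Cr^{-i}$ for $i\le3$, and let $v=u-P$. Then
$$
r^{-2}\|\theta v\|_\infty+[\theta v]\le C,\qquad\|A(\theta v)\|_\infty\le C(1+\|Av\|_\infty).
$$
\end{lemma}

\begin{proof}
(i) Choose a ball $B''\supset B\cup B'$ whose radius is at most $C(R)$ times the smaller of the two radii. Let $P''$ be a best approximation of $u$ on $B''$. Then $\|P-P''\|_B\le C(R)$. Since $P-P''\in\Pc$, also $\|P-P''\|_{B''}\le C(R)$, and (i) follows.

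(ii) If $\varrho(B,B')\le1$, then $\|P-P'\|_B\le C$ by (i), and the claim follows. In general, join $B$ to $B'$ by steps of length at most $1$ along a geodesic, and take best approximations on the intermediate balls.

(iii) Clearly $|P|\le2$ on $B$. By (ii), with $B'=B(x,1)$ and $P'=0$, we have $|\nabla^2P|\le C\log(2/r)$. Hence the oscillation of $AP$ on $B$ is at most $Cr\log(2/r)\le C$. Also
$$
(AP)*\eta_r(x)=(Au)*\eta_r(x)-(A(u-P))*\eta_r(x).
$$
The first term on the right is bounded, and so is the second, by two integrations by parts.

(iv) Normalize $B$. By (i), $|v|\le C$ on $B(0,3)$, so \eqref{m1}--\eqref{m3} hold for $v$ on $B(0,2)$. Hence $\theta v_t$ satisfies \eqref{crit} for $\theta v$, up to a constant factor. Moreover, $A(\theta v)-\theta Av$ involves only the values of $v$ and $\nabla v$ on $B(0,2)$, which are bounded.
\end{proof}

We write $y=(y',y_n)$. The next result says that the trace of $X$ to a Zygmund graph does not depend on $A$.

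\begin{theorem}\label{GRAPH}
Let $\varphi:\R^{n-1}\to\R$ and $\|\varphi\|_Z\le C_0$. With constants that may also depend on $C_0$, the following holds.

(a) If $u\in Z(\R^n)$, then the function $y'\mapsto u(y',\varphi(y'))$ has norm at most $C\|u\|_Z$ in $Z(\R^{n-1})$.

(b) There is a linear operator $v\mapsto U$ from $Z(\R^{n-1})$ to $X$ such that $U(y',\varphi(y'))=v(y')$ and $\|U\|_X\le C\|v\|_Z$.
\end{theorem}

\begin{proof}
(a) Let $\|u\|_Z\le1$. By \eqref{m1}--\eqref{m3}, the function $u_t(y',\varphi_t(y'))$ differs from $u(y',\varphi(y'))$ by at most $Ct^2$. Its third derivatives are bounded by $C(t^{-1}+\log^2(2/t))\le C/t$. Now apply \eqref{crit}.

(b) If $A=0$, take $U(y)=v(y')$. Let $A$ be elliptic and $\|v\|_Z\le1$. Put $t_j=2^{-j}$ for $j\ge0$. We write $v_j,\varphi_j$ for the mollifications of $v,\varphi$ at scale $t_j$, and regard them as functions of $y$. Put
$$
s:=y_n-\varphi(y'),\quad s_j:=y_n-\varphi_j(y'),\quad c_j:=A(y,\nabla s_j)^{-1}Av_j,\quad U_j:=v_j-\tfrac12s_j^2c_j .
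$$
Since $1\le|\nabla s_j|\le C$, the estimates \eqref{m1}--\eqref{m3} give
\begin{gather*}
|\nabla^2s_j|+|c_j|\le C(j+1),\qquad|\nabla c_j|\le Ct_j^{-1},\qquad|\nabla^2c_j|\le Ct_j^{-2},\\
|c_{j+1}-c_j|\le C,\qquad|s-s_j|\le bt_j^2,\qquad|\nabla(s-s_j)|\le Ct_j,
\end{gather*}
with a constant $b$ satisfying $1\le b\le C$.

Let $\Sigma_j:=\{|s|\le6bt_j\}$. By the choice of $c_j$, the terms $Av_j$ and $A(y,\nabla s_j)c_j$ cancel in $AU_j$. Hence
\begin{equation}\label{AU}
|AU_j|\le C\big(|s_j||\nabla^2s_j||c_j|+|s_j||\nabla c_j|+s_j^2|\nabla^2c_j|\big)\le C\quad\text{on }\Sigma_j .
\end{equation}
From the identity
$$
U_{j+1}-U_j=v_{j+1}-v_j-\tfrac12s_{j+1}^2(c_{j+1}-c_j)-\tfrac12(s_{j+1}^2-s_j^2)c_j
$$
we obtain
\begin{equation}\label{DU}
|U_{j+1}-U_j|\le Ct_j^2,\qquad|\nabla(U_{j+1}-U_j)|\le Ct_j\quad\text{on }\Sigma_j .
\end{equation}
Also $|U_0|+|\nabla U_0|\le C$ on $\Sigma_0$.

Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put $\chi_j:=\chi(s_j/(2bt_j))$. Then $\chi_j=1$ where $|s|\le bt_j$, and $\chi_j=0$ where $|s|\ge5bt_j$. Moreover, $|\nabla^i\chi_j|\le Ct_j^{-i}$ for $i\le2$. Define
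$$
U:=\chi_0U_0+\sum_{j\ge0}\chi_{j+1}(U_{j+1}-U_j).
$$
By \eqref{DU} the series converges uniformly and $|U|\le C$. On the graph, $U=\lim U_j=v$. By \eqref{AU} and \eqref{DU}, $|AV|\le C$ for each single term $V$ of the series.

Let $U^{(J)}$ be the partial sum ending with the term that contains $\chi_J$. Fix $y$, and let $i\le J$ be the largest index with $|s(y)|<bt_i$. Near $y$, the terms containing $\chi_0,\dots,\chi_i$ add up to $U_i$, and at most three further terms are non-zero. If there is no such $i$, at most three terms are non-zero near $y$. Thus $|AU^{(J)}|\le C$ everywhere. Consequently $\|AU\|_\infty\le C$, and \eqref{ell} completes the proof.
\end{proof}

\begin{lemma}\label{IFT}
There is $\varepsilon_0=\varepsilon_0(n)>0$ with the following property. If $w:\R^n\to\R$, $\|w\|_Z\le\varepsilon_0$ and $|b|\le2$, then the set $\{y:y_n+w(y)=b\}$ is the graph of a function $\varphi$ with $\|\varphi\|_Z\le C$.
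\end{lemma}

\begin{proof}
Choose $\varepsilon_0$ so that $|\nabla w|\le1/2$ and $|\nabla w_t|\le1/2$ for $t\le1$. The equations $y_n+w(y)=b$ and $y_n+w_t(y)=b$ then define bounded functions $y_n=\varphi(y')$ and $y_n=\varphi^t(y')$. They satisfy $|\varphi-\varphi^t|\le2\|w-w_t\|_\infty\le Ct^2$. Implicit differentiation gives in turn $|\nabla\varphi^t|\le C$, $|\nabla^2\varphi^t|\le C\log(2/t)$ and $|\nabla^3\varphi^t|\le C/t$. Now apply \eqref{crit}.
\end{proof}

\section{Flat balls and fields of polynomials}

Let $D:=dn(n+1)/2$ be the dimension of the space of Hessians of elements of $\Pc$. We identify this space with $\R^D$. Define
$$
N(0,1):=2,\qquad N(n,d):=N(n-1,1)\,(2^D\dim\Pc+1).
$$
Theorem \ref{MAIN} will follow from the next statement about finite sets.

\begin{theorem}\label{FIN}
Let $A$ be elliptic or zero, and let $E\subset\R^n$ be finite. There is a linear operator $T:(\R^d)^E\to X$ such that $Tf=f$ on $E$ and
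$$
\|Tf\|_X\le C\max\{\|f\|_{X|_S}:S\subset E,\ \#S\le N(n,d)\}.
$$
\end{theorem}

We argue by induction on $n$; for $n=0$ there is nothing to prove. In this section and the next we assume the theorem for scalar functions in $Z(\R^{n-1})$. We put $k:=N(n-1,1)\ge2$ and fix a finite set $E\subset\R^n$.

Given $f:E\to\R^d$, a ball $B$ and $\lambda>0$, we let $\Gamma_f(B,\lambda)$ denote the set of all $P\in\Pc$ with the following property: for every $S\subset E$ with $\#S\le k$, including $S=\emptyset$, there is a function $u$ such that
$$
u=f\ \text{on }S,\qquad\|u\|_X\le\lambda,\qquad\|u-P\|_B\le\lambda .
$$
This set is convex and compact. By Lemma \ref{LOC}(i),
\begin{equation}\label{move}
\Gamma_f(B,\lambda)\subset\Gamma_f(B',C(R)\lambda)\quad\text{if }\varrho(B,B')\le R .
\end{equation}
Let $M>2$ be a large constant, to be fixed in the proof of Lemma \ref{FLAT}.

\begin{definition}
{\rm A ball $B$ is {\it flat} if $\Gamma_0(B,1)$ contains an affine function $\ell$ with $\|\ell\|_B\ge M$. Here the subscript $0$ stands for the zero function on $E$.}
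\end{definition}

Every $\ell\in\Gamma_0(B(x,r),1)$ satisfies $\|\ell\|_{B(x,r)}\le1+r^{-2}$. Hence flat balls have radius less than $1$.

On the other hand, all sufficiently small balls are flat. Indeed, let $\delta\le1$ be a positive lower bound for the distances between points of $E$. The ball $B(x,\delta/3)$ contains at most one point $p\in E$; if there is none, put $p=x$. Let $\ell(y):=c\delta(y_1-p_1)e$, where $e\in\R^d$ is a unit vector. Let $\theta$ be a standard cutoff supported in $B(x,\delta/3)$ and equal to $1$ on $B(x,\delta/6)$. Then $\theta\ell=0$ on $E$, and $\|\theta\ell\|_X\le1$ if $c$ is small. Thus for $r\le\delta/6$ we have $\ell\in\Gamma_0(B(x,r),1)$, while $\|\ell\|_{B(x,r)}\ge c\delta/r$.

\begin{lemma}\label{FLAT}
Suppose that $B$ is contained in a flat ball. Then $B$ can be normalized so that $E\cap B$ lies on the graph of a function $\varphi:\R^{n-1}\to\R$ with $\|\varphi\|_Z\le C$.
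\end{lemma}

\begin{proof}
We may assume that $E\cap B\ne\emptyset$. Suppose first that $B$ itself is flat. Normalize it and pass to a suitable component of $\ell$. We obtain a scalar affine function $\ell$ such that $\sup_B|\ell|\ge M/\sqrt d$ and, for every $S\subset E\cap B$ with $\#S\le k$, there is a scalar function $\phi$ satisfying
$$
\phi=0\ \text{on }S,\qquad[\phi]\le1,\qquad\sup_B|\phi-\ell|\le1 .
$$
In particular, $|\ell|\le1$ on $E\cap B$. Hence $a:=|\nabla\ell|\ge(M/\sqrt d-1)/2$, and $a\ge1$ if $M$ is large. After a rotation, $\ell(y)=a(y_n-b)$ with $|b|\le2$.

Let $\theta$ be a cutoff supported in $B(0,2)$ and equal to $1$ on $B$. Put $w:=a^{-1}\theta(\phi-\ell)$. By Lemma \ref{LOC}(iv), $\|w\|_Z\le C/a$. We fix $M=M(n,d)$ so large that this is at most $\varepsilon_0$. On $S$ we have $y_n+w(y)=b$. By Lemma \ref{IFT}, $S$ lies on the graph of a function of $Z$-norm at most $C$.

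Since $k\ge2$, it follows that the projection $y\mapsto y'$ is injective on $E\cap B$. Thus $y'\mapsto y_n$ is a function on the projection of $E\cap B$. Its restrictions to subsets of at most $k$ points have trace norm at most $C$. The induction hypothesis provides $\varphi$.

Now let $B=B(x,r)$ lie inside a flat ball, which we have normalized, with the function $\varphi$ just found. After normalizing $B$, the graph of $\varphi$ becomes that of
$$
\tilde\varphi(y'):=r^{-1}\big(\varphi(x'+ry')-x_n\big).
$$
We have $[\tilde\varphi]=r[\varphi]\le C$ and $|\nabla\tilde\varphi|\le C$. The graph meets the unit ball, so $|\tilde\varphi|\le C$ for $|y'|\le1$. It remains to multiply $\tilde\varphi$ by a cutoff and to apply Lemma \ref{LOC}(iv).
\end{proof}

Given a closed dyadic cube $Q$ with center $x_Q$ and side length $\delta_Q$, we put $B_Q:=B(x_Q,2\sqrt n\,\delta_Q)$. Then $3Q\subset B_Q$. We call $Q$ {\it good} if $B_Q$ is contained in a flat ball. If a dyadic cube $R$ meets $Q$ and $\delta_R\le\delta_Q/2$, then $B_R\subset B_Q$. Therefore
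\begin{equation}\label{good}
Q\text{ is good},\ \ R\cap Q\ne\emptyset,\ \ \delta_R\le\delta_Q/2\quad\Longrightarrow\quad R\text{ is good}.
\end{equation}
All small cubes are good, and no cube with $\delta_Q\ge1$ is good. Hence the family $\Wc$ of maximal good cubes tiles $\R^n$.

By \eqref{good}, the side lengths of touching cubes of $\Wc$ differ by a factor of at most $2$. It follows that two cubes $Q,Q'\in\Wc$ that do not touch are at distance at least $\frac12\max(\delta_Q,\delta_{Q'})$ in the uniform norm. We fix a smooth partition of unity $\{\theta_Q:Q\in\Wc\}$ such that $\theta_Q$ is supported in $\frac98Q$ and $|\nabla^i\theta_Q|\le C\delta_Q^{-i}$ for $i\le3$. The support of $\theta_{Q'}$ meets $\frac32Q$ only if $Q'$ touches $Q$.

Let $\Mc$ be the family of dyadic cubes of side length at most $1$ that contain a cube of $\Wc$. We give it the metric $\varrho(Q,Q'):=\varrho(B_Q,B_{Q'})$, and note that $\varrho(Q,Q')\ge c$ for $Q\ne Q'$. The parent $Q^+$ of a cube $Q\in\Mc$ is not good, so the ball $B_{Q^+}$ is not flat.

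\begin{definition}
{\rm A family $(P_Q)_{Q\in\Mc}$ in $\Pc$ is a {\it $\lambda$-field for $f$} if}
$$
P_Q\in\Gamma_f(B_Q,\lambda),\qquad|\nabla^2P_Q-\nabla^2P_{Q'}|\le\lambda\varrho(Q,Q')\qquad(Q,Q'\in\Mc).
$$
\end{definition}

Only the Hessians are required to vary slowly. The next lemma shows that the lower order terms then do so automatically.

\begin{lemma}\label{RIGID}
Let $(P_Q)$ be a $1$-field for $f$. If $Q,Q'\in\Mc$ intersect and $1/2\le\delta_Q/\delta_{Q'}\le2$, then $\|P_Q-P_{Q'}\|_{B_Q}\le C$.
\end{lemma}

\begin{proof}
Let $B=B_{Q^+}$. By \eqref{move}, $P_Q-P_{Q'}\in\Gamma_0(B,C)$. Write $P_Q-P_{Q'}=\ell+q$, where $\ell$ is affine and $q$ vanishes together with its gradient at the center of $B$. Since $\varrho(Q,Q')\le C$, we have $\|q\|_B\le C$. Hence $\ell\in\Gamma_0(B,C_1)$ for some constant $C_1$, that is, $\ell/C_1\in\Gamma_0(B,1)$. The ball $B$ is not flat, so $\|\ell\|_B<C_1M$.
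\end{proof}

\begin{proposition}\label{PATCH}
There is a linear map $(f,(P_Q)_{Q\in\Mc})\mapsto u$ such that $u=f$ on $E$, and $\|u\|_X\le C\lambda$ whenever $(P_Q)$ is a $\lambda$-field for $f$.
\end{proposition}

\begin{proof}
For the estimates we may assume that $\lambda=1$.

{\it Step 1: local extensions.} Let $Q\in\Wc$. We construct $w_Q$, linear in $(f,P_Q)$, such that
\begin{equation}\label{wQ}
w_Q=f-P_Q\ \text{on }E\cap B_Q,\qquad\delta_Q^{-2}\|w_Q\|_\infty+[w_Q]+\|Aw_Q\|_\infty\le C .
\end{equation}
If $E\cap B_Q=\emptyset$, take $w_Q=0$. Otherwise normalize $B_Q$ as in Lemma \ref{FLAT}; the rotation and the function $\varphi$ depend only on $E$ and $Q$. Let $E'$ be the projection of $E\cap B_Q$ to $\R^{n-1}$, and put $g(y'):=(f-P_Q)(y',\varphi(y'))$ on $E'$.

Let $S\subset E\cap B_Q$ with $\#S\le k$, and take a function $u_S$ as in the definition of $\Gamma_f(B_Q,1)$. By Lemma \ref{LOC}(iv), a cutoff of $u_S-P_Q$ has $Z$-norm at most $C$ and equals $f-P_Q$ on $S$. By Theorem \ref{GRAPH}(a), the restriction of $g$ to the projection of $S$ has trace norm at most $C$ with respect to $Z(\R^{n-1})$.

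The induction hypothesis, applied to each component, extends $g$ linearly to a function $v$ with $\|v\|_Z\le C$. We extend $v$ from the graph by Theorem \ref{GRAPH}(b) and undo the normalization. This gives \eqref{wQ}.

{\it Step 2: patching.} Put
$$
u:=\sum_{Q\in\Wc}\theta_Q(P_Q+w_Q).
$$
Clearly $u=f$ on $E$. For $Q\in\Wc$ we have $u=P_Q+V_Q$ on $\frac32Q$, where
$$
V_Q:=\sum_{Q'\in\Wc,\ Q'\cap Q\ne\emptyset}\theta_{Q'}(P_{Q'}-P_Q+w_{Q'}).
$$
The number of terms is bounded. By Lemma \ref{RIGID}, \eqref{wQ} and Lemma \ref{LOC}(iv),
\begin{equation}\label{VQ}
\delta_Q^{-2}\|V_Q\|_\infty+[V_Q]+\|AV_Q\|_\infty\le C .
\end{equation}
By Lemma \ref{LOC}(iii), $|P_Q|+|AP_Q|\le C$ on $B_Q$. Hence $\|u\|_\infty+\|Au\|_\infty\le C$. For elliptic $A$ this completes the proof, by \eqref{ell}.

{\it Step 3: the estimate of $[u]$.} This step is needed when $A=0$. Let $B=B(x,r)$ with $x\in Q\in\Wc$. If $r\le\delta_Q/4$, then $B\subset\frac32Q$, and \eqref{VQ} gives $\min_P\|u-P\|_B\le C$. If $r\ge1/4$, then $\|u\|_B\le C$.

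In the remaining case, let $R\supset Q$ be the smallest dyadic cube with $\delta_R\ge4r$. Then $\delta_R<8r$, $R\in\Mc$, and $R$ is not good. A point $y\in B$ lies in a dyadic cube $R'$ that meets $R$ and has the same size. By \eqref{good}, $R'$ is not properly contained in a cube of $\Wc$. Hence there is a chain $R_0\subset R_1\subset\dots\subset R_m=R'$ in $\Mc$ such that $y\in R_0\in\Wc$ and $R_{i+1}=R_i^+$. By \eqref{VQ} and Lemma \ref{RIGID},
$$
|u(y)-P_R(y)|\le|V_{R_0}(y)|+\sum_{i<m}|(P_{R_i}-P_{R_{i+1}})(y)|+|(P_{R'}-P_R)(y)|\le C\sum_{i\le m}\delta_{R_i}^2\le Cr^2 .
$$
Thus $\|u-P_R\|_B\le C$.
\end{proof}

\section{Lipschitz selections of Hessians}

It remains to construct the fields. The main result of this section is the following.

\begin{theorem}\label{FIELD}
(a) If $\|f\|_{X|_S}\le1$ for all $S\subset E$ with $\#S\le N(n,d)$, then there is a $C$-field for $f$.

(b) There is a linear map $f\mapsto(P_Q)_{Q\in\Mc}$ such that $(P_Q)$ is a $C$-field for $f$ whenever $\|f\|_{X|_E}\le1$.
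\end{theorem}

We use two known results.

\medskip
\noindent{\bf Theorem A} (Fefferman and Shvartsman \cite[Theorem 1.1]{FS}). {\it Let $F$ assign a non-empty compact convex subset of $\R^D$ to each point of a metric space. Suppose that the restriction of $F$ to every set of at most $2^D$ points has a selection with Lipschitz constant at most $\lambda$. Then $F$ has a selection with Lipschitz constant at most $C(D)\lambda$.}

\medskip
\noindent{\bf Theorem B} (Brudnyi and Shvartsman \cite[Proposition 5.33]{BS1}; see also \cite{BB}). {\it For every non-empty subset of $\HH$ there is a linear operator that extends real Lipschitz functions from this subset to $\HH$ and increases Lipschitz constants by a factor of at most $C(n)$.}

\medskip
Part (b) requires a linear selection lemma. Its proof is an induction on the number of long axes of a convex set, a device used in other forms in \cite{F1,FS}. Let $\BB$ be the Euclidean unit ball of $\R^D$.

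\begin{lemma}\label{LINSEL}
Let $K(z)\subset\R^D$, $z\in\Mc$, be compact convex sets, symmetric about $0$, such that
\begin{equation}\label{K}
c\BB\subset K(z)\subset C\big(K(z')+\varrho(z,z')\BB\big)\qquad(z,z'\in\Mc).
\end{equation}
Call $g:\Mc\to\R^D$ coherent if $g(z)-g(z')\in K(z)+\varrho(z,z')\BB$ for all $z,z'$. There is a linear operator $g\mapsto h$, defined on the multiples of coherent maps, such that for coherent $g$ the map $h$ is $C$-Lipschitz and $g(z)-h(z)\in CK(z)$ for all $z$.
\end{lemma}

\begin{proof}
By John's theorem there are ellipsoids $\Ec(z)$ with $\Ec(z)\subset K(z)\subset\sqrt D\,\Ec(z)$. Let $s_1(z)\ge\dots\ge s_D(z)\ge c$ be the lengths of their semiaxes. Let $U_j(z)$ be the span of the first $j$ axes, and let $\Pi_j(z)$ be the orthogonal projection onto $U_j(z)^\perp$. In particular, $\Pi_0=I$. For $0\le j<D$ we have, at each $z$,
\begin{equation}\label{axes}
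\Pi_jK\subset Cs_{j+1}\BB,\qquad(I-\Pi_j)K\subset CK,\qquad s_j\BB\cap U_j\subset K\quad(j\ge1).
\end{equation}

Put $h_{-1}:=0$. For $j=0,\dots,D-1$ we construct $C$-Lipschitz maps $h_j$, linear in $g$, such that
\begin{equation}\label{hj}
g(z)-h_j(z)\in C\big(K(z)+s_{j+1}(z)\BB\big).
\end{equation}
Since $s_D\BB\subset K$, we can then take $h=h_{D-1}$.

Suppose that $h_{j-1}$ has been constructed. Put $g_j:=\Pi_j(g-h_{j-1})$ and $s:=s_{j+1}$. We claim that
\begin{equation}\label{near}
|g_j(z)-g_j(z')|\le C\big(\varrho(z,z')+s(z)+s(z')\big).
\end{equation}
For $j=0$ this follows from coherence. Let $j\ge1$. By \eqref{axes} and by \eqref{hj} for $h_{j-1}$,
\begin{equation}\label{gj}
|g_j(z)|\le Cs_j(z),\qquad g(z)-h_{j-1}(z)-g_j(z)\in CK(z).
\end{equation}
From \eqref{gj}, \eqref{K} and the Lipschitz bound for $h_{j-1}$ we obtain $g_j(z)-g_j(z')\in C(K(z)+\varrho(z,z')\BB)$. Hence
$$
|\Pi_j(z)(g_j(z)-g_j(z'))|\le C\big(s(z)+\varrho(z,z')\big).
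$$

It remains to estimate the component in $U_j(z)$. By symmetry we may assume that $s_j(z')\le s_j(z)$. Let $e\in U_j(z)$ be a unit vector. Then $\langle e,g_j(z)\rangle=0$ and $s_j(z)e\in K(z)$. By \eqref{K} and \eqref{axes},
$$
s_j(z)\,|\Pi_j(z')e|\le C\big(s(z')+\varrho(z,z')\big).
$$
Therefore
$$
|\langle e,g_j(z')\rangle|\le|\Pi_j(z')e|\cdot Cs_j(z')\le C\big(s(z')+\varrho(z,z')\big),
$$
and \eqref{near} follows.

Next we choose a set $\Nc\subset\Mc$ that does not depend on $g$. We go through the classes $\{z:2^i\le s(z)<2^{i+1}\}$ in increasing order of $i$; this is possible because $s\ge c$. From each class we add a maximal subset subject to the condition
$$
\varrho(z,z')\ge s(z)+s(z')\quad\text{for distinct }z,z'\in\Nc .
$$
By maximality, for every $z\in\Mc$ there is $z'\in\Nc$ with $s(z')\le2s(z)$ and $\varrho(z,z')\le3s(z)$.

By \eqref{near}, $g_j$ is $C$-Lipschitz on $\Nc$. Let $\tilde g_j$ be the extension of $g_j|_\Nc$ given by Theorem B. Comparing values at $z$ and $z'$, we get $|\tilde g_j(z)-g_j(z)|\le Cs(z)$. The second relation in \eqref{gj} is trivial for $j=0$, so it holds in all cases. It shows that $h_j:=h_{j-1}+\tilde g_j$ satisfies \eqref{hj}.
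\end{proof}

\begin{proof}[Proof of Theorem \ref{FIELD}]
(a) Put $F(Q):=\{\nabla^2P:P\in\Gamma_f(B_Q,1)\}$. Let $Q_1,\dots,Q_m\in\Mc$ be distinct, with $m\le2^D$. For $S\subset E$, let $H(S)$ be the set of all $(P_1,\dots,P_m)\in\Pc^m$ for which there is a function $u$ such that
$$
u=f\ \text{on }S,\qquad\|u\|_X\le1,\qquad\|u-P_i\|_{B_{Q_i}}\le1\quad(1\le i\le m).
$$
The sets $H(S)$ are convex and decrease as $S$ increases. They are non-empty for $\#S\le N(n,d)$.

By the definition of $N(n,d)$, any $m\dim\Pc+1$ of the sets $H(S)$ with $\#S\le k$ have a common point. By Helly's theorem all of them have a common point $(P_1,\dots,P_m)$. Then $P_i\in\Gamma_f(B_{Q_i},1)$. By Lemma \ref{LOC}(ii), $|\nabla^2P_i-\nabla^2P_j|\le C\varrho(Q_i,Q_j)$.

Thus $F$ satisfies the hypotheses of Theorem A, and it has a $C$-Lipschitz selection $h$. Choose $P_Q\in\Gamma_f(B_Q,1)$ with $\nabla^2P_Q=h(Q)$.

(b) We use the following fact. Let $\pi$ be a surjective linear map defined on a finite dimensional normed space, and let $\dim\ker\pi=m$. Then $\pi$ has a linear right inverse $\tau$ with $\|\tau\pi v\|\le(m+1)\|v\|$ for all $v$. Indeed, by Auerbach's lemma there is a projection onto $\ker\pi$ of norm at most $m$.

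For $Q\in\Mc$ define a norm on $(\R^d)^E\times\Pc$ by
$$
|(f,P)|_Q:=\min\big\{\max(\|u\|_X,\|u-P\|_{B_Q}):\ u=f\text{ on }E\big\}.
$$
Since $[u]\le\|u\|_X$, we have $\min_P|(f,P)|_Q=\|f\|_{X|_E}$. Put
$$
K(Q):=\{\nabla^2P:|(0,P)|_Q\le1\}.
$$
The fact above gives linear maps $G_Q:(\R^d)^E\to\Pc$ and $\tau_Q:\R^D\to\Pc$ such that $\nabla^2\tau_Q\kappa=\kappa$ for all $\kappa$, and
$$
|(f,G_Qf)|_Q\le C\|f\|_{X|_E},\qquad|(0,\tau_Q\kappa)|_Q\le C\quad(\kappa\in K(Q)).
$$

Suppose that $|(f,P')|_{Q'}\le\lambda$. Take a corresponding function $u$ and its best approximation $P$ on $B_Q$; if $Q=Q'$, take $P=P'$. By Lemma \ref{LOC}(ii),
\begin{equation}\label{transfer}
|(f,P)|_Q\le\lambda,\qquad|\nabla^2P-\nabla^2P'|\le C\lambda\varrho(Q,Q').
\end{equation}
With $f=0$ this gives the second inclusion in \eqref{K}. The first inclusion follows by taking $u=0$ and homogeneous quadratic polynomials centered at $x_Q$.

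Let $\|f\|_{X|_E}\le1$ and put $g(Q):=\nabla^2G_Qf$. Apply \eqref{transfer} with $P'=G_{Q'}f$. Then $|(0,G_Qf-P)|_Q\le C$, and hence
$$
g(Q)-g(Q')\in C\big(K(Q)+\varrho(Q,Q')\BB\big).
$$
Let $h$ be the map given by Lemma \ref{LINSEL}, and put
$$
P_Q:=G_Qf+\tau_Q(h(Q)-g(Q)).
$$
This is linear in $f$. Also $\nabla^2P_Q=h(Q)$ and $|(f,P_Q)|_Q\le C$. The last inequality implies that $P_Q\in\Gamma_f(B_Q,C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FIN}]
Theorem \ref{FIELD}(b) and Proposition \ref{PATCH} give a linear extension operator with $\|Tf\|_X\le C\|f\|_{X|_E}$. Theorem \ref{FIELD}(a) and Proposition \ref{PATCH} show that $\|f\|_{X|_E}\le C\max\|f\|_{X|_S}$, where $S\subset E$ and $\#S\le N(n,d)$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
We pass to infinite sets by a generalized limit, as in \cite{FIL}. For each finite $F\subset E$, let $T_F$ be the operator of Theorem \ref{FIN}. Fix an ultrafilter on the family of finite subsets of $E$ that contains all the sets $\{F:F\supset F_0\}$.

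Suppose that $\lambda:=\sup\{\|f\|_{W^A|_S}:S\subset E,\ \#S\le N\}$ is finite. By \eqref{ell}, the functions $T_F(f|_F)$ have norm at most $C\lambda$ in $X$. By compactness they converge locally uniformly along the ultrafilter. The limit $Tf$ is linear in $f$, equals $f$ on $E$, and satisfies $\|Tf\|_{W^A}\le C\lambda$. This proves (a). Since $\lambda\le\|f\|_{W^A|_E}$, it also proves (b).
\end{proof}

\section{Extremal interpolation and integrable harmonic functions}

If $A$ has constant coefficients, a dilation shows that Theorem \ref{MAIN} holds, with the same $N$ and $\gamma$, for each of the norms
$$
\|u\|_{(R)}:=R^{-2}\|u\|_\infty+\|Au\|_\infty,\qquad R>0 .
$$

\begin{proof}[Proof of Corollary \ref{FAV}]
The first inequality is trivial. Let $\lambda>I_A(f,S)$ for all $S\subset E$ with $\#S\le N$. For each such $S$ choose $u_S\in W^A$ with $u_S=f$ on $S$ and $\|Au_S\|_\infty<\lambda$. There are finitely many sets $S$, so for large $R$ we have $\|u_S\|_{(R)}\le\lambda$ for all of them. Hence $f$ has an extension $u$ with $\|Au\|_\infty\le\|u\|_{(R)}\le\gamma\lambda$.
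\end{proof}

\begin{proof}[Proof of Theorem \ref{BERG}]
Let $A=\Delta$. Choose increasing open sets $\Omega_j\Subset\Omega$ whose union is $\Omega$, and put $E_j:=\R^n\setminus\Omega_j$. Let $T_j$ be a linear extension operator from $E_j$ of norm at most $\gamma$ with respect to $\|\cdot\|_{(j)}$.

Let $\Phi$ be the standard fundamental solution of $\Delta$, and let $\chi\in C_c^\infty(\R^n)$ equal $1$ near the origin. For $\psi\in C_c^\infty(\Omega)$ put
$$
u_j:=\chi(\cdot/j)\,(\Phi*\psi),\qquad v_j:=T_j(u_j|_{E_j}).
$$
At infinity, $\Phi*\psi$ grows at most logarithmically and its gradient is bounded. Hence $\|\Delta u_j-\psi\|_\infty\to0$ and $\|u_j\|_{(j)}\to\|\psi\|_\infty$.

Fix a free ultrafilter $\mathcal U$ on the positive integers. For $w\in L^1(\Omega)$ define
$$
\langle\Pi w,\psi\rangle:=\lim_{\mathcal U}\int_\Omega w\,\Delta v_j\,dx .
$$
This expression is bilinear in $(w,\psi)$, and its absolute value is at most $\gamma\|w\|_1\|\psi\|_\infty$. Thus $\Pi w$ is a measure on $\Omega$ of total variation at most $\gamma\|w\|_1$.

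Let $\psi=\Delta\phi$ with $\phi\in C_c^\infty(\Omega)$. For large $j$ the function $u_j$ equals $\phi$ and vanishes on $E_j$, so that $v_j=0$. Hence $\Delta(\Pi w)=0$. By Weyl's lemma, $\Pi w\in b^1(\Omega)$.

Now let $w\in b^1(\Omega)$. The function $u_j-v_j$ has compact support in $\Omega$, so $\int_\Omega w\,\Delta(u_j-v_j)\,dx=0$. Therefore $\langle\Pi w,\psi\rangle=\int w\psi\,dx$, that is, $\Pi w=w$. Thus $\Pi$ is the required projection.

Finally, the unit ball of $b^1(\Omega)$ is compact for locally uniform convergence. Hence $b^1(\Omega)$ is a separable dual space and has the Radon--Nikod\'ym property. By a theorem of Lewis and Stegall \cite{LS}, an infinite dimensional complemented subspace of $L^1$ with this property is isomorphic to $\ell^1$.
\end{proof}

\section{An elliptic operator without the finiteness property}

\begin{proof}[Proof of Theorem \ref{FOUR}]
The operator is elliptic because $|\xi_1\xi_2\xi_3^2|\le\frac14\xi_1^4+\frac14\xi_2^4+\frac12\xi_3^4$. Fix $\theta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put
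$$
f(x):=\sum_{j\ge0}x_1^4\,\theta(2^jx_1),\qquad x\in E .
$$

{\it Finite subsets.} Let $S\subset E$ consist of $N$ points, and let $Y\subset\R$ be the set of their third coordinates. Fix $j\ge0$ and put $t=2^{-j}$. Choose $\psi_j\in C^\infty(\R)$ equal to $1$ where $\dist(\cdot,Y)\le t$ and to $0$ where $\dist(\cdot,Y)\ge2t$, with $|\psi_j^{(i)}|\le Ct^{-i}$ for $i\le4$.

Each component $I$ of the set $\{\dist(\cdot,Y)<3t\}$ is an interval of length at most $6Nt$. Let $s_I$ be its midpoint. Put $G_j(s):=(s-s_I)^2\psi_j(s)$ on each such $I$, and $G_j:=0$ elsewhere. Define
$$
w_j(x):=\theta(x_1/t)\,\theta(x_2/t)\,\big(x_1^4\psi_j(x_3)-12\,x_1x_2\,G_j(x_3)\big).
$$
Then $|\nabla^iw_j|\le CN^2t^{4-i}$ for $i\le4$.

Let $\delta(x)$ be the distance from $x$ to $\{(0,0)\}\times Y$ in the uniform norm. Where $\delta>2t$ we have $w_j=0$. Where $\delta<t$ we have
$$
w_j=x_1^4-12x_1x_2(x_3-s_I)^2,\qquad Aw_j=24-24=0 .
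$$
So $Aw_j$ is supported in $\{2^{-j}\le\delta\le2^{1-j}\}$, and each point lies in at most two of these sets. Therefore $u:=\sum_jw_j$ satisfies $\|u\|_{W^A}\le CN^2$. At the points of $S$ we have $x_1x_2=0$ and $\psi_j(x_3)=1$, so $u=f$ on $S$.

{\it The whole set.} Suppose that $u\in W^A$ and $u=f$ on $E$. The constants below may depend on $u$. Let $\zeta$ be a Schwartz function whose Fourier transform has compact support and equals $1$ near $0$. Put $v_j:=u*\zeta_{2^{-j}}$.

The spectrum of $v_{j+1}-v_j$ lies in an annulus $|\xi|\approx2^j$. Dividing by the symbol of $A$ on this annulus, we obtain $\|\nabla^i(v_{j+1}-v_j)\|_\infty\le C_i2^{j(i-4)}$. Hence, with $t=2^{-J}$,
\begin{equation}\label{LP}
|u-v_J|\le Ct^4,\qquad|\nabla^3v_J|\le C,\qquad|\nabla^5v_J|\le C/t,\qquad|Av_J|\le C .
\end{equation}

Let $p=(0,0,s)$. The three lines through $p$ parallel to the coordinate axes lie in $E$. By \eqref{LP},
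$$
\partial_i^4v_J(p)=t^{-4}\sum_{l=0}^4(-1)^l\binom4lf(p+lte_i)+O(1),\qquad i=1,2,3,
$$
uniformly in $s$ and $J$. For $i=2,3$ the sum is zero. For $i=1$, each term of the series for $f$ with $j\le J-2$ contributes $24$ to the right-hand side. The terms with $j>J$ contribute nothing, and the two remaining terms contribute $O(1)$.

Since $Av_J=O(1)$, it follows that
$$
\partial_1\partial_2\partial_3^2v_J(0,0,s)=-24J+O(1)\qquad(s\in\R).
$$
Integrating over $0\le s\le1$ and using $|\nabla^3v_J|\le C$, we get $24J\le C$ for all $J$. This is a contradiction.
\end{proof}

In this example there is no analog of Theorem \ref{GRAPH}(b). Along the line where the two planes meet, the growth of $\partial_1^4u$ can be compensated only by a tangential derivative of $\partial_1\partial_2u$. That can be arranged near finitely many points of the line, but not along an interval. We do not know which elliptic operators of higher order have the finiteness property, or whether $\Delta^2$ is one of them.

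\end{document}
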